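\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cstab}{C_{\mathrm{stab}}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[The Helmholtz equation with rough random coefficients]{Frequency-independent stability for the Helmholtz equation with rough random coefficients}
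\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stability constant of the Helmholtz equation in dimension $d\ge2$ when the wave speed oscillates on all length scales. The known frequency-independent bounds need at least one-sided control of a derivative of the wave speed, and they can be destroyed by perturbations which are arbitrarily small in any H\"older norm of order $\alpha<1$. We prove that they survive small \emph{random} multiscale perturbations of order $\alpha>3/4$: with probability close to one, a single constant bounds the solution operator at all frequencies simultaneously. The result covers nowhere differentiable Mat\'ern fields, the interior impedance problem, and scattering with any smooth non-trapping background. We also show that $3/4$ is the sharp exponent. For each $\alpha<3/4$ there is a random medium of the same type whose stability constant is almost surely unbounded, however small the amplitude.
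\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq:H}
-\Delta u-\omega^2 n\,u=f,\qquad n=c^{-2},
\end{equation}
in dimension $d\geq2$, with frequency $\omega\ge\omega_0>0$ and variable wave speed $c$. We treat two settings.
\begin{itemize}
\item[(I)] The equation holds in a bounded Lipschitz domain $\Omega$, with the impedance condition $\partial_\nu u-\ri(\omega/c)u=0$ on $\Gamma=\partial\Omega$.
\item[(S)] The equation holds in $\R^d$, $u$ satisfies the Sommerfeld radiation condition, and $\Omega$ is a ball containing the supports of $f$ and $n-1$.
\end{itemize}
In both cases the stability constant $\C_{}$\!\!\!\!\!\! $\Cstab(\omega)$ is the smallest number such that
\begin{equation}\label{eq:stab}
\|\nabla u\|_{L^2(\Omega)}+\omega\|u\|_{L^2(\Omega)}\le \Cstab(\omega)\|f\|_{L^2(\Omega)}\qquad\text{for all }f .
\end{equation}

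Graham and Sauter \cite{GS} showed that this constant governs the finite element analysis of \eqref{eq:H}. They bounded it independently of $\omega$ when $\Omega$ is star-shaped and $c$ is Lipschitz with
\begin{equation}\label{eq:GS}
\frac{x\cdot\nabla c}{c}\le 1-\theta\qquad\text{for some }\theta>0 .
\end{equation}
Since \eqref{eq:GS} excludes rapid oscillation, they asked what happens without it. For $d=1$ they obtained a frequency-independent bound in terms of the total variation of the coefficients.

For $d\ge2$ there is no bound of that kind. If $\alpha<1$ and $\ell$ is small, a radial bump of height $\ell^\alpha$ and width $\ell$, placed on a sphere, creates a circular ray and makes $\Cstab$ unbounded. This perturbation is small in total variation and in every H\"older norm of order below $\alpha$. But it is highly organized, whereas the fine structure of natural media is usually modelled as random. We therefore ask whether a \emph{typical} rough medium is stable uniformly in the frequency.

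We consider $n=n_0+\eps q$, where $n_0$ is a smooth stable background and $q=\sum_j q_j$. The $q_j$ are independent centred random fields of size $2^{-j\alpha}$ and correlation length $2^{-j}$. The amplitude $\eps$ is small, but it does not depend on $\omega$. Our answer has two parts.
\begin{itemize}
\item If $\alpha>3/4$, then $\sup_{\omega\ge\omega_0}\Cstab(\omega)\le C$ outside an event of probability $O(\eps^N)$, for every $N$ (Theorem \ref{thm:main}).
\item If $\alpha<3/4$, there is such a field $q$ for which, almost surely, $\sup_{\omega\ge\omega_0}\Cstab(\omega)=\infty$ for every $\eps\in(0,1)$ (Theorem \ref{thm:sharp}).
\end{itemize}
The first statement is not a perturbation result for the solution. The random phase accumulated across $\Omega$ is of order $\eps\omega$, and for $\alpha<1$ the force in the ray equations is in general only a distribution.

The exponent has a simple explanation. Along a straight segment of length $L$, the scale $\ell$ deflects a ray by about $\ell^{\alpha-1/2}L^{1/2}$. This would suggest the threshold $1/2$. However, once the ray has moved sideways by $\ell$ it meets new random variables, and this happens at $L=\ell^{1-2\alpha/3}$. The worst ray can therefore collect deflections of one sign from consecutive segments. Its curvature is $\ell/L^2=\ell^{4\alpha/3-1}$, which is small precisely when $\alpha>3/4$.

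In \S\ref{sec:main} we state the results and reduce stability to a commutator estimate. In \S\ref{sec:rays} we treat the large scales, by an estimate which holds for all rays at once. In \S\ref{sec:waves} we treat the remaining scales by a martingale argument for the wave field itself. The two are combined in \S\ref{sec:proof}, and sharpness is proved in \S\ref{sec:sharp}.

\subsection{Applications}
Random fields with power-law spectra, such as Mat\'ern (or von K\'arm\'an) fields, are standard models of small-scale heterogeneity in seismology and acoustics. In uncertainty quantification they are often represented by multilevel series with localized terms. Both types of model are covered below. A bound for $\Cstab$ is the input from PDE theory which frequency-explicit error estimates require; see \cite[\S4]{GS} and the survey \cite{GaSp}.

\subsection{Literature on this topic}
Conditions like \eqref{eq:GS} appear in \cite{PV,GS}. In \cite{GPS,MS} they are relaxed to one-sided conditions, which allow jumps of a favourable sign. For smooth coefficients, uniform stability follows from the absence of trapped rays; we use the escape functions of \cite{GM}. This theory was extended to $C^{1,1}$ coefficients in \cite{GSW}, and the related observability estimates to $C^1$ coefficients in \cite{BDL}. For H\"older coefficients observability fails in general \cite{CZ}, and the general resolvent bounds \cite{Vo} grow faster than exponentially. Polynomial bounds hold if a small set of frequencies is removed \cite{LSW}. Oscillating coefficients in one dimension are studied in \cite{GS,ST}.

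For random media, Feng, Lin and Lorton \cite{FLL} allow rough perturbations of size $O(\omega^{-1})$. Pembery and Spence \cite{PS} allow perturbations of fixed size, provided that almost every realization satisfies a condition like \eqref{eq:GS}. To our knowledge, Theorem \ref{thm:main} is the first frequency-independent bound for $d\ge2$ in a fixed random medium whose radial derivative is unbounded in both directions.

Several ideas used here have precedents. Square-root cancellation in operator norm was exploited for random Schr\"odinger operators by Bourgain \cite{Bo} and, through matrix concentration, by Black, Drogin and Hern\'andez \cite{BDH}. In those works the disorder has a single correlation length. Averaging of random forces along trajectories is central in \cite{KP,RS}, and identity \eqref{eq:CG} below is the device of \cite{CG}. Our proof adds a multiscale shadowing lemma, from which dynamic programming produces an escape function that is Lipschitz in the momentum uniformly in the number of scales. It then couples this function to a martingale estimate for the full two-way equation.

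\subsection{Some notation}
We put $h=1/\omega$ (no meshes occur in this paper), $D=-\ri\nabla$ and $\ell_j=2^{-j}$. The $L^2$ inner product is $\langle\cdot,\cdot\rangle$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm, and $\|u\|_{H^1_h}=\|u\|+\|h\nabla u\|$. We write $\lesssim$ for an inequality with a deterministic constant independent of $h$, $\eps$ and the scale indices. We use the quantization $\Op(b)=b(x,hD)$, and we identify a function $\chi(\xi)$ with the multiplier $\chi(hD)$. For the Calder\'on--Vaillancourt theorem and the G\aa rding inequalities we refer to \cite[Chap.~4]{Zw}.

\section{Frequency-Independent Estimates for $d\ge2$}\label{sec:main}

\begin{assumption}\label{ass:back}
The background $n_0=c_0^{-2}\in C^\infty(\R^d)$ is positive and equals $1$ outside a compact set.
\begin{enumerate}
\item In case {\rm(I)}, $\Omega$ is star-shaped with respect to a ball centred at the origin, and $c_0$ satisfies \eqref{eq:GS} in $\Omega$.
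\item In case {\rm(S)}, every solution of $\dot x=\xi$, $\dot\xi=\frac12\nabla n_0(x)$ with $|\xi|^2=n_0(x)$ tends to infinity as $t\to\pm\infty$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{ass:q}
We have $q=\sum_{j\ge0}q_j$, where the $q_j$ are independent, real, smooth random functions supported in a fixed compact set $\Omega_0\subset\Omega$. There are positive constants $\alpha,\varrho,C_0,C_1,\dots$ such that:
\begin{enumerate}
\item $\|\nabla^kq_j\|_{L^\infty}\le C_k\ell_j^{\alpha-k}$ for all $j,k\ge0$;
\item $\E q_j(x)=0$ for all $j$ and $x$;
\item the restrictions of $q_j$ to any two sets at distance at least $\varrho\ell_j$ are independent.
\end{enumerate}
\end{assumption}

Neither stationarity nor non-degeneracy is required. An example is the series $\sum_{j,z}2^{-j\alpha}Y_{j,z}\varphi(2^jx-z)$, with $z\in\mathbb Z^d$, multiplied by a cutoff. Here $\varphi\in C_c^\infty$ and the $Y_{j,z}\in[-1,1]$ are independent and centred.

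\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:back} and \ref{ass:q} hold with $\alpha>3/4$, and let $n=n_0+\eps q$. There are $\eps_0,C>0$, and for each $N$ a constant $C'_N$, such that
\[
\Prob\Big(\sup_{\omega\ge\omega_0}\Cstab(\omega)\le C\Big)\ \ge\ 1-C'_N\eps^N\qquad\text{for }0<\eps\le\eps_0 .
\]
These constants depend on the law of $q$ only through $\Omega_0$ and the constants in Assumption \ref{ass:q}.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $0<\alpha<3/4$. There is a field $q$ satisfying Assumption \ref{ass:q}, with $|q|\le1$, which almost surely has the following property. For every $\eps\in(0,1)$, the medium $n=1+\eps q$ has $\sup_{\omega\ge\omega_0}\Cstab(\omega)=\infty$.
\end{theorem}

The next statement is deduced from Theorem \ref{thm:main} in the Appendix.

\begin{corollary}\label{cor:mat}
Let $Z$ be the centred stationary Gaussian field with spectral density $(1+|k|^2)^{-s-d/2}$, where $s>3/4$, and let $\phi\in C_c^\infty(\Omega)$ be real. Under Assumption \ref{ass:back}, the conclusion of Theorem \ref{thm:main} holds for $n=n_0+\eps\phi Z$.
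\end{corollary}

\begin{remark}
The exceptional event cannot be removed in general, since $q$ may resemble the radial bump of the Introduction with positive probability. Theorem \ref{thm:sharp} shows sharpness within the class of Assumption \ref{ass:q}, by a non-stationary example. We do not decide the endpoint $\alpha=3/4$, or the case of Mat\'ern fields with $s\le3/4$.
\end{remark}

Until the end of \S\ref{sec:proof} we assume $3/4<\alpha<1$ and $\varrho=1$. This can be arranged by decreasing $\alpha$ and dilating space. We set
\[
W_0=\tfrac12n_0,\quad V_j=\tfrac12\eps q_j,\quad V=\sum_jV_j,\quad H=-\tfrac12h^2\Delta-W_0-V,\quad \cN(u)=\|u\|+h^{-1}\|Hu\| .
\]
For a function $W(x)$ and a symbol $g$, let $\cB(W,g)=\frac{\ri}{h}[\Op(g),W]$. Then
\begin{equation}\label{eq:comm}
\tfrac{\ri}{h}[H,\Op(g)]=\Op\big(\xi\cdot\partial_xg-\tfrac{\ri h}{2}\Delta_xg\big)+\cB(W_0+V,g).
\end{equation}
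For a fixed symbol $g$, the norm of $\cB(V,g)$ can be of order $\eps h^{\alpha-1}$. The following theorem says that this operator is nevertheless small on approximate solutions.

\begin{theorem}\label{thm:key}
Let $g_0\in C_c^\infty(\R^{2d})$ be real and let $\delta>0$. Outside an event of probability $O(\eps^N)$, for every $N$, we have
\[
|\Re\langle\cB(V,g_0)u,u\rangle|\le\delta\,\cN(u)^2\qquad\text{for all }h>0,\ u\in H^2(\R^d).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:key}]
By the Fredholm alternative it is enough to prove \eqref{eq:stab} as an a priori bound.

\emph{Step 1: the Rellich term.} For $v\in H^2(\R^d)$ let $\fm(v)=-\int V\operatorname{div}(x|v|^2)$. Choose $\chi\in C_c^\infty$ equal to $1$ on a large ball. Since $n$ is bounded in $C^{0,\alpha}$, we have $\|[n,\chi]\|\lesssim h^\alpha$. Ellipticity then gives
\begin{equation}\label{eq:ell}
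\|(1-\chi)v\|_{H^1_h}\lesssim\|H(1-\chi)v\|\lesssim h^\alpha\cN(v).
\end{equation}
Let $g_*=\phi_1(x)\chi_1(\xi)\,x\cdot\xi$, with cutoffs $\phi_1=1$ near $\Omega_0$ and $\chi_1=1$ near $\supp\chi$. The quadratic forms $\fm$ and $\langle\cB(V,g_*)\cdot,\cdot\rangle$ are both bounded by $C\eps h^{\alpha-1}$ on $H^1_h$; for $\fm$, integrate by parts in the terms with $\ell_j\ge h$. They agree at $\chi v$ up to $O(\eps h^\infty)\|v\|^2$. So by \eqref{eq:ell} they differ at $v$ by $O(\eps h^{2\alpha-1})\cN(v)^2$. On the event given by Theorem \ref{thm:key} for $g_*$, it follows that
\begin{equation}\label{eq:m}
|\fm(v)|\le(\delta+C\eps)\cN(v)^2 .
\end{equation}

\emph{Step 2: case {\rm(I)}.} Let $Y=\|u\|_{H^1_h(\Omega)}$. Take $\phi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\Omega_0$, so that $\cN(\phi u)\lesssim Y+h\|f\|$. We use the Rellich identity from the proof of \cite[Theorem 3.2]{GS}, for the coefficient $n_0$ and the source $f+2\omega^2Vu$:
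\begin{multline*}
(2-d)\|\nabla u\|^2+\omega^2\int_\Omega(dn+x\cdot\nabla n_0)|u|^2+2\omega^2\fm(\phi u)+\int_\Gamma(x\cdot\nu)|\nabla u|^2\\
=2\Re\langle f,x\cdot\nabla u\rangle+\omega^2\int_\Gamma(x\cdot\nu)n|u|^2+2\Re\int_\Gamma\partial_\nu u\,\overline{x\cdot\nabla u}.
\end{multline*}
Testing \eqref{eq:H} with $u$ gives $\|\nabla u\|^2=\omega^2\int n|u|^2+\Re\langle f,u\rangle$ and $\omega\|u\|^2_{L^2(\Gamma)}\lesssim\|f\|\|u\|$. Now $x\cdot\nu$ is bounded below by a positive constant, and $2n_0+x\cdot\nabla n_0\ge2\theta n_0$. Young's inequality on $\Gamma$ and \eqref{eq:m} therefore yield
\[
Y^2\lesssim h\|f\|Y+(\delta+\eps)(Y+h\|f\|)^2 .
\]
For small $\delta$ and $\eps$ this is \eqref{eq:stab}.

\emph{Step 3: case {\rm(S)}.} On a bounded frequency interval, the bound follows from the unperturbed problem by a Neumann series. So we may take $h$ small.

Let $X_0=\xi\cdot\partial_x+\nabla W_0\cdot\partial_\xi$. There is a real $g_0\in C_c^\infty$ with $X_0(x\cdot\xi+g_0)\ge\frac12$ on the set $\{|\xi|^2=n_0\}$ \cite{GM}. Indeed, let $0\le\zeta\in C_c^\infty(\R^d)$ equal $1$ on a large ball. Near that set we take $g_0=-M\zeta(x/R)\int_0^\infty\zeta(x(t))\,dt$, with $M$ large and then $R$ large.

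We enlarge $\Omega$ to a ball $\{|x|<R'\}$, and take $\phi$ as above, equal to $1$ also near $\supp(n_0-1)$ and the $x$-support of $g_0$. The Morawetz inequality \cite{GPS,MS} states that an outgoing solution with coefficient $n_0$ and source $\tilde f$ satisfies
\[
\int_\Omega|\nabla u|^2+\omega^2(n_0+x\cdot\nabla n_0)|u|^2\le2\Re\big\langle\tilde f,\ x\cdot\nabla u-\ri\omega R'u+\tfrac{d-1}2u\big\rangle .
\]
Take $\tilde f=f+2\omega^2Vu$, and put $Q=h\|f\|Y+(\delta+\eps+h)(Y+h\|f\|)^2$. By \eqref{eq:m}, the left-hand side is at most $C\omega^2Q$. Next, $H(\phi u)=\frac12h^2\phi f$ near the $x$-support of $g_0$. Hence \eqref{eq:comm} and Theorem \ref{thm:key} give $|\Re\langle\Op(X_0g_0)\phi u,\phi u\rangle|\lesssim Q$. Adding the two estimates, we find
\[
\Re\langle\Op(b)\phi u,\phi u\rangle+\int_\Omega(1-\phi^2)\big(|h\nabla u|^2+|u|^2\big)\le CQ,
\]
where $b=|\xi|^2+n_0+x\cdot\nabla n_0+2X_0g_0$. We have $b\ge1$ where $p:=|\xi|^2-n_0$ vanishes. Hence $b+Cp^2/(1+|\xi|^2)\gtrsim1+|\xi|^2$ for large $C$. Also $\|\Op(p)\phi u\|\lesssim(h+\eps)\cN(\phi u)$. G\aa rding's inequality now gives $Y^2\lesssim Q$, and \eqref{eq:stab} follows.
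\end{proof}

\subsection{Reductions for Theorem \ref{thm:key}}\label{sec:red}
Since $\|\cB(V,g_0)\|\lesssim\eps/h$, only the range $h<\eps^{1/2}$ matters.

By a partition of unity we may assume that the $x$-support of $g_0$ lies in a small ball. Multiplying $u$ by a cutoff equal to $1$ near this ball changes the form by $O(h^\infty)\|u\|^2$, and increases $\cN(u)$ by at most a constant factor. We may then alter $n_0$ off the support of the cutoff, divide $H$ by a constant, and rescale $h$, $\xi$ and $q$. Thus we may assume that $n_0-1\in C_c^\infty$ and
\begin{equation}\label{eq:near1}
|n_0-1|+\eps\sum_j|q_j|\le1/100 .
\end{equation}

Finally, changing $1/h$ by at most $1$ changes $\cB(V,g_0)$ by $O(\eps)$ in norm, and $\cN(u)$ by a bounded factor. So it suffices to consider integer values of $1/h$.

\section{Large Scales: An Estimate for All Rays}\label{sec:rays}

Fix $\kappa>0$ with $\kappa(1+\|\nabla W_0\|_\infty)\le\frac14$ and $\kappa^2\|\nabla^2W_0\|_\infty\le\frac18$. Let $\delta>0$ be small. In this section, constants do not depend on $\delta$ unless this is indicated. Put
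\[
L_j=\kappa\ell_j^{1/2},\qquad \delta_j=\delta\,\ell_j^{(\alpha-3/4)/2},\qquad F_j=\nabla\Big(W_0+\sum_{i<j}V_i\Big).
\]
A \emph{$j$-ray} is a solution of $\ddot\gamma=F_j(\gamma)$ on $[0,L_j]$ with $\frac12\le|\dot\gamma(0)|\le2$. Let $E_j$ be the event that
\begin{equation}\label{eq:Ej}
\Big|\int_0^t\nabla^kV_j(\gamma(s)+y)\,ds\Big|\le\delta_jL_j^{3-2k},\qquad k=1,2,3,
\end{equation}
for all $j$-rays $\gamma$, all $y\in\R^d$ and all $t\le L_j$.

Denote the integral in \eqref{eq:Ej} by $\Phi(t,y)$. For any absolutely continuous curve $x=\gamma+Y$,
\begin{equation}\label{eq:CG}
\int_0^t\nabla^kV_j(x(s))\,ds=\Phi(t,Y(t))-\int_0^t\partial_y\Phi(s,Y(s))\,\dot Y(s)\,ds .
\end{equation}
Hence, on $E_j$,
\begin{equation}\label{eq:avg}
\int_0^t|\dot x-\dot\gamma|\le2L_j^2\quad\Longrightarrow\quad\Big|\int_0^t\nabla^kV_j(x)\,ds\Big|\le3\delta_jL_j^{3-2k},\qquad k=1,2 .
\end{equation}

A \emph{path} is an absolutely continuous map $(x,\xi):[0,t_1]\to\R^{2d}$ with $\frac12\le|\xi(0)|\le2$. Its \emph{$j$-defect} is
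\[
\fd_j=\sup_{t\le t_1}\Big|\xi(t)-\xi(0)-\int_0^tF_j(x)\,ds\Big|+\frac1{L_j}\int_0^{t_1}|\dot x-\xi|\,ds .
\]

\begin{lemma}[Shadowing]\label{lem:shadow}
Suppose that $E_i$ holds for all $i<j$. If a path has $t_1\le L_j$ and $\fd_j\le L_j$, then $\fd_i\le L_i$ for all $i\le j$. Moreover, the $j$-ray $\gamma$ with the same initial data satisfies $\int_0^{t_1}|\dot x-\dot\gamma|\le2L_j\fd_j$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $i<j$ and suppose that $\fd_{i+1}\le L_{i+1}$. The $i$-defect of the restriction to $[0,t]$ is continuous in $t$ and vanishes at $t=0$. As long as it is at most $L_i$, the induction hypothesis and \eqref{eq:avg} give $|\int_0^t\nabla V_i(x)|\le3\delta_iL_i$. In that case it is at most $L_{i+1}+3\delta L_i<L_i$. Therefore $\fd_i\le L_i$, and the first claim follows by descent.

The same argument applies to $(\gamma,\dot\gamma)$. So both $x$ and $\gamma$ satisfy the hypothesis of \eqref{eq:avg} at each level $i<j$, relative to the same $i$-ray. Their convex combinations then satisfy it too. Put
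\[
Y=x-\gamma,\qquad M(t)=\int_0^t\!\!\int_0^1\nabla F_j(\gamma+\sigma Y)\,d\sigma\,ds .
\]
For small $\delta$ we obtain
\[
|M(t)|\le L_j\|\nabla^2W_0\|_\infty+3\sum_{i<j}\frac{\delta_i}{L_i}\le\frac1{4L_j}.
\]
With $I=\int_0^{t_1}|\dot Y|$, an integration by parts gives
\[
\Big|\int_0^t\big(F_j(x)-F_j(\gamma)\big)\Big|=\Big|M(t)Y(t)-\int_0^tM\dot Y\Big|\le\frac I{2L_j}.
\]
It follows that $I\le L_j\fd_j+I/2$.
\end{proof}

\begin{lemma}\label{lem:prob}
The event $\bigcap_jE_j$ has probability at least $1-C_\delta e^{-c_\delta/\eps^2}$, for some $c_\delta>0$.
\end{lemma}

\begin{proof}
We condition on $q_0,\dots,q_{j-1}$, which determine the $j$-rays, and assume that $E_i$ holds for $i<j$. By Lemma \ref{lem:shadow} a $j$-ray has $\fd_0\le\kappa$. Hence $|\dot\gamma(t)-\dot\gamma(0)|\le\frac14$, and $\gamma$ advances in its initial direction with speed at least $\frac14$.

Fix $\gamma,y,t,k$, and cut $[0,t]$ into $O(\ell_j^{-1/2})$ intervals of length $4\ell_j$ (the last may be shorter). Each contributes to \eqref{eq:Ej} a centred term of size $O(\eps\ell_j^{\alpha-k+1})$. Terms of the same parity are independent. By Hoeffding's inequality, the integral exceeds half the stated bound with probability at most
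\[
C\exp\big(-c\,\delta^2\eps^{-2}\ell_j^{-(\alpha-3/4)}\big).
\]

It remains to pass to a net. Let $\gamma,\gamma'$ be $j$-rays whose initial data differ by $\rho\le c\ell_j^3$. Shift $\gamma'$ and $\dot\gamma'$ by constants so that they have the initial values of $\gamma$ and $\dot\gamma$. The resulting path has $\fd_j\lesssim\ell_j^{-2}\rho$. Lemma \ref{lem:shadow} then gives $|\gamma-\gamma'|\lesssim\ell_j^{-2}\rho$. Rays starting far away are straight, and $V_j$ has compact support. So we may restrict $\gamma(0)$ and $y$ to bounded sets. A net of $C_\delta\ell_j^{-C}$ values of $(\gamma(0),\dot\gamma(0),y,t)$ therefore suffices. Summing over the net and over $j$ completes the proof.
\end{proof}

We now fix $J$ and write
\[
\lambda=\ell_J,\qquad\tau=\lambda^{1/2}\le\tfrac1{10},\qquad V_{\rm c}=\sum_{j\le J}V_j,\qquad X=\xi\cdot\partial_x+F_{J+1}(x)\cdot\partial_\xi .
\]
The \emph{cost} of a path is
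\[
\cC=\int_0^{t_1}\Big(1+L_J^{-1}|\dot x-\xi|+|\dot\xi-F_{J+1}(x)|\Big)\,dt .
\]

\begin{lemma}\label{lem:path}
On $E_0\cap\dots\cap E_J$, every path in $\mathcal P=\{\frac12\le|\xi|\le2\}$ satisfies
\[
\Big|\int_0^{t_1}\nabla V_{\rm c}(x)\cdot\partial_\xi g_0(x,\xi)\,dt\Big|\le C_*\delta(1+\cC),
\]
where $C_*$ does not depend on $J$ or $\delta$.
\end{lemma}

\begin{proof}
We first show, by downward induction on $j\le J$, that every path in $\mathcal P$ satisfies
\begin{equation}\label{eq:one}
\Big|\int\nabla V_j(x)\,dt\Big|\le3\delta_j(L_j+4\cC).
\end{equation}
Cut the path into at most $1+4\cC/L_j$ pieces, each of cost at most $L_j/4$. On any initial segment of a piece, the induction hypothesis gives
\[
\fd_j\le\frac{L_j}4+6L_j\sum_{i>j}\delta_i+\sup_t\Big|\int_0^t\nabla V_j(x)\Big| .
\]
As long as $\fd_j\le L_j$, the last term is at most $3\delta_jL_j$, by Lemma \ref{lem:shadow} and \eqref{eq:avg}. Since $\sum_i\delta_i\lesssim\delta$, the right-hand side is then less than $L_j$. By continuity these bounds hold on the whole piece, and \eqref{eq:one} follows.

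For the lemma it is enough to treat paths with $\cC\le1$. By \eqref{eq:one}, $I(t)=\int_0^t\nabla V_{\rm c}(x)$ is $O(\delta)$. The curves $x$ and $\tilde\xi=\xi-I$ have total variation $O(1)$. We conclude by integrating
\[
\frac d{dt}\big[g_0(x,\xi)-g_0(x,\tilde\xi)\big]=\nabla V_{\rm c}(x)\cdot\partial_\xi g_0(x,\xi)+O(\delta)\big(|\dot x|+|\dot{\tilde\xi}|\big).\qedhere
\]
\end{proof}

For $\ell\le\lambda$, let $\Sigma(\ell)$ be the class of symbols which are supported in a fixed ball in $\xi$ and satisfy
\[
|\partial_x^\beta\partial_\xi^{\beta'}b|\le C_{\beta\beta'}(\ell\tau)^{-|\beta|}\tau^{-|\beta'|}
\]
with deterministic constants. The class grows as $\ell$ decreases. It is preserved by the substitution $x\mapsto x+s\xi$ when $|s|\lesssim\ell$.

\begin{proposition}\label{prop:corr}
On $E_0\cap\dots\cap E_J$ there is a real symbol $g$, depending measurably on $q_0,\dots,q_J$, such that $g$, $\partial_\xi g$ and $\tau\partial_xg$ belong to $\delta\,\Sigma(\lambda)$, and
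\begin{equation}\label{eq:sub}
Xg\ge\nabla V_{\rm c}\cdot\partial_\xi g_0-C(\delta+\lambda^{1/4})\qquad\text{for }\tfrac34\le|\xi|\le\tfrac32 .
\end{equation}
\end{proposition}

\begin{proof}
For $z\in\mathcal P$, let $G(z)$ be the supremum of
\[
\int\nabla V_{\rm c}\cdot\partial_\xi g_0\,dt-C_*\delta\,\cC
\]
over all paths in $\mathcal P$ which end at $z$. It is lower semicontinuous as a function of $V_{\rm c}\in C^1$, hence measurable. Lemma \ref{lem:path} gives $0\le G\le C_*\delta$.

We may append to a path a straight segment, traversed in arbitrarily short time. This shows that $G$ is locally Lipschitz in the interior of $\mathcal P$, with $|\partial_\xi G|\le C_*\delta$ and $|\partial_xG|\le C_*\delta/L_J$. Appending an integral curve of $X$ shows that $XG\ge\nabla V_{\rm c}\cdot\partial_\xi g_0-C_*\delta$ almost everywhere.

Let $g$ be obtained by mollifying $G$ at scale $\lambda\tau$ in $x$ and $\tau$ in $\xi$, and multiplying by a cutoff in $\xi$ which equals $1$ near $\{\frac34\le|\xi|\le\frac32\}$. Commuting $X$ with the mollifier produces an error of at most
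\[
\tau\|\partial_xG\|_\infty+\lambda\tau\|\nabla F_{J+1}\|_\infty\|\partial_\xi G\|_\infty\lesssim\delta .
\]
Mollification changes $\nabla V_{\rm c}\cdot\partial_\xi g_0$ by $O(\lambda^{\alpha-1}\tau)=O(\lambda^{1/4})$. This proves \eqref{eq:sub}.
\end{proof}

\section{Small Scales: A Martingale Estimate for Waves}\label{sec:waves}

Let $h$ be small and $\eta=\frac25(\alpha-\frac34)<\frac1{10}$. Choose $J$ so that $h^\eta/2<\lambda\le h^\eta$. Let $J_1$ be the largest index with $\ell_{J_1}\ge h^{4/5}$, and set
\[
V_{\rm m}=\sum_{J<j\le J_1}V_j,\qquad V_{\rm f}=\sum_{j>J_1}V_j,\qquad W_{\rm s}=W_0+V_{\rm c}+V_{\rm m},\qquad H_{\rm s}=-\tfrac12h^2\Delta-W_{\rm s}.
\]
For a random variable $Z$ we write $Z\prec z$ if $\Prob(Z>h^{-\sigma}z)\le C_{\sigma,N}h^N$ for all $\sigma,N>0$. The constants are uniform in $\eps$, in the scale indices and in the parameter $T$ below. They depend on symbols only through the bounds defining their class. We call $Z$ \emph{negligible} if $Z\prec h^N$ for all $N$. Estimates for arbitrary functions $u,v$ are meant as estimates of operator norms, so that the exceptional event does not depend on $u,v$.

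The goal of this section is the following result.

\begin{proposition}\label{prop:wave}
Let $g$ depend only on $q_0,\dots,q_J$, with $g,\partial_\xi g\in\Sigma(\lambda)$. Then
\[
\sup_{u\ne0}\frac{|\langle\cB(V_{\rm m}+V_{\rm f},g)u,u\rangle|}{\cN(u)^2}\prec\lambda^{\alpha-3/4}.
\]
\end{proposition}

We need three facts from the symbol calculus, for $h^{4/5}\le\ell\le\lambda$. They hold because $h/(\ell\tau^2)\lesssim h^{1/10}$.
\begin{enumerate}
\item[(C1)] If $b\in\Sigma(\ell)$, then $\|\Op(b)\|\lesssim1$. Restricting the kernel of $\Op(b)$ to $|x-y|\le\frac12h^{4/5}$ changes it by $O(h^\infty)$ in norm.
\item[(C2)] Let $g,\partial_\xi g\in\Sigma(\ell)$, and let $|\partial^\beta W|\lesssim\ell^{\alpha-|\beta|}$ for $\beta\neq0$. For large $M$,
\[
\cB(W,g)=\Op(b)+O(h),\qquad b=\sum_{1\le|\beta|\le M}\frac{(-\ri h)^{|\beta|-1}}{\beta!}\,\partial_\xi^\beta g\;\partial^\beta W\in\ell^{\alpha-1}\Sigma(\ell).
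\]
\item[(C3)] Call $\chi(\xi)$ a \emph{cutoff} if it is smooth, independent of $h$, constant near infinity and $[0,1]$-valued. If two cutoffs $\chi,\psi$ have disjoint supports, then $\|\psi W_{\rm s}\chi\|=O(h^\infty)$.
\end{enumerate}
The norm bound in (C1) is the Calder\'on--Vaillancourt theorem after rescaling. The kernel of $\Op(b)$ is $O(h^{-d}(1+\tau|x-y|/h)^{-N})$ for every $N$. With Schur's test this gives the rest of (C1) and, by Taylor expansion of $W$, also (C2). Finally, (C3) follows from the decay of the Fourier transform of $W_{\rm s}-\frac12$.

For $h\le T\le\tau$ define
\[
R_T=(TH_{\rm s}/h-\ri)^{-1},\qquad\|u\|_T^2=\|R_T^{-1}u\|^2=\|u\|^2+(T/h)^2\|H_{\rm s}u\|^2,
\]
and, for an operator $A$, put $\|A\|_T=\|R_T^*AR_T\|\le\|A\|$. Thus $\|A\|_T$ is the best constant in $|\langle Au,v\rangle|\le\|A\|_T\|u\|_T\|v\|_T$.

\subsection{Waves transversal to a family of hyperplanes}
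For a unit vector $e$ we write $t=x\cdot e$, and denote by $\xi'$ the component of $\xi$ orthogonal to $e$. Let $\Pi_e$ be the orthogonal projection onto the frequencies $|\xi'|\le4/5$.

\begin{definition}\label{def:cent}
Let $h^{4/5}\le\ell\le1$. A random operator $A$ is \emph{$(e,\ell)$-centred} if the following conditions hold.
\begin{enumerate}
\item We have $\|A\|\lesssim1$, and the Hilbert--Schmidt norm of $A$ is $O(h^{-C})$. The kernel of $A$ is supported in $\{|x|\le C,\ |x-y|\le\ell\}$.
\item There is a filtration $(\cF_k)_{k\in\mathbb Z}$ such that $W_{\rm s}|_{\{t\le(k+2)\ell\}}$ is $\cF_k$-measurable, and $A_k=\mathbf 1_{\{k\ell\le t<(k+1)\ell\}}A$ is $\cF_{k+20}$-measurable with $\E[A_k|\cF_k]=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:mart}
If $A$ is $(e,\ell)$-centred, then $|\langle Au,v\rangle|\prec(\ell/T)^{1/2}\|u\|_T\|v\|_T$ for all $u,v\in H^2(\R^d)$ in the range of $\Pi_e$.
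\end{lemma}

\begin{proof}
We may assume $T>\ell$. Regard $u$ as a function of $t$ with values in $\mathcal K=\Pi_eL^2(e^\perp)$. It satisfies
\[
h^2\ddot u+K(t)u=-2\Pi_eH_{\rm s}u,\qquad K(t)=\Pi_e\big(2W_{\rm s}(t,\cdot)-|hD'|^2\big)\Pi_e .
\]
By \eqref{eq:near1}, $\frac14\le K\le2$ on $\mathcal K$. Since $\alpha>3/4$, we have $\|\dot K\|\lesssim h^{-1/5}$ and $\|\ddot K\|\lesssim h^{-1}$.

We work on a fixed bounded $t$-interval which covers the support of the kernel. Let $S(t)$ be the fundamental solution of the homogeneous equation, acting on pairs $(u,-\ri h\dot u)$ and normalized at the left endpoint. By Lemma \ref{lem:adiab}, $S$ and $S^{-1}$ are uniformly bounded. Let $S_1$ be the first row of $S$. Variation of constants gives $u(t)=S_1(t)w(t)$, where
\begin{equation}\label{eq:w}
\|w\|_{L^2}+T\|\dot w\|_{L^2}\lesssim\|u\|_{H^1_h}+(T/h)\|H_{\rm s}u\|\lesssim\|u\|_T .
\end{equation}
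Likewise $v=S_1w'$.

In $\langle A_ku,v\rangle$ we replace $w$ and $w'$ by their values $w_k,w_k'$ at $t=k\ell$. By \eqref{eq:w} the total error is $O(\ell/T)\|u\|_T\|v\|_T$. What remains is $\sum_k\langle M_kw_k,w'_k\rangle$, with $M_k=U_k^*A_kU_k$. Here $U_k$ maps $z\in\mathcal K^2$ to the function $S_1(t)z$, restricted to $(k-1)\ell\le t\le(k+2)\ell$.

The operator $U_k$ is $\cF_k$-measurable and has norm $O(\ell^{1/2})$. So $\|M_k\|\lesssim\ell$, and along each residue class modulo $20$ the $M_k$ are martingale differences. For such differences and $p\ge2$, the Schatten norms satisfy \cite{RX}
\[
\Big(\E\Big\|\sum_kM_k\Big\|_{S_p}^p\Big)^{2/p}\le(p-1)\sum_k\big(\E\|M_k\|^p_{S_p}\big)^{2/p}.
\]
Interpolation with the Hilbert--Schmidt bound gives $\|M_k\|_{S_p}\lesssim\ell h^{-C/p}$. We take $p$ large, and use Markov's inequality and a union bound. This shows that the largest norm of a sum of at most $2T/\ell$ consecutive $M_k$ is $\prec(\ell T)^{1/2}$.

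Finally, group the indices into blocks which correspond to intervals $I$ of length comparable to $T$. On each of these,
\[
\sup_I|w|+\int_I|\dot w|\lesssim T^{-1/2}\big(\|w\|_{L^2(I)}+T\|\dot w\|_{L^2(I)}\big).
\]
Summation by parts in each block and the Cauchy--Schwarz inequality give the bound $(\ell T)^{1/2}T^{-1}\|u\|_T\|v\|_T$.
\end{proof}

\subsection{Waves in all directions}
To apply Lemma \ref{lem:mart} we must split a wave into directional pieces without increasing $\|\cdot\|_T$. This is possible if directions barely change in time $T$, in the following sense:
\[
(P_T)\qquad \|\psi R_T\chi\|\ \text{ is negligible for all cutoffs $\chi,\psi$ with disjoint supports.}
\]
We first derive estimates from $(P_T)$, and then use them to prove $(P_{T'})$ for a larger time $T'$.

Fix a finite partition of unity by cutoffs, $1=\sum_{\mu\ge0}\chi_\mu$. We require that $\chi_0$ vanish where $||\xi|-1|\le\frac1{40}$. For $\mu\ge1$ we require that $\chi_\mu$ be supported within distance $\frac1{20}$ of a unit vector $e_\mu$. Choose cutoffs $\chi_\mu'$ equal to $1$ near $\supp\chi_\mu$, with $\chi_0'=0$ where $||\xi|-1|\le\frac1{50}$. For $\mu\ge1$ choose also $\chi_\mu''$ equal to $1$ on $\supp\chi'_\mu$ and supported within distance $\frac1{10}$ of $e_\mu$.

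\begin{lemma}\label{lem:dec}
Assume $(P_T)$, and let $\|A\|\lesssim1$. Suppose that, whenever $\mu\ge1$ and $e\cdot e_\mu\ge2^{-1/2}$, the operator $A\chi_\mu''$ is $(e,\ell)$-centred up to an error of norm $O(h^\infty)$. Then $\|A\|_T\prec(\ell/T)^{1/2}$.
\end{lemma}

\begin{proof}
Write $u=R_Tf$ with $\|f\|=1$, and put
\[
u_\mu=\chi'_\mu R_T\chi_\mu f,\qquad r_\mu=(1-\chi'_\mu)R_T\chi_\mu f .
\]
By $(P_T)$, $\|r_\mu\|$ is negligible. Moreover,
\[
-\tfrac12h^2\Delta r_\mu=\ri(h/T)r_\mu+(1-\chi_\mu')W_{\rm s}R_T\chi_\mu f .
\]
Inserting an intermediate cutoff and using (C3) and $(P_T)$, we see that this is negligible as well. Thus $u=\sum u_\mu$ up to a negligible error, and $\|u_\mu\|_T\prec1$. We decompose $v$ in the same way.

By \eqref{eq:near1} and the support of $\chi_0'$, we have $\|u_0\|\lesssim\|H_{\rm s}u_0\|\prec h/T\le(\ell/T)^{1/2}$. This bounds all terms which involve $u_0$ or $v_0$. For $\mu,\mu'\ge1$, let $e$ bisect the smaller of the angles between $e_\mu$ and $\pm e_{\mu'}$. Then $e\cdot e_\mu\ge2^{-1/2}$. Taking the supports of the $\chi'_\mu$ within distance $\frac1{15}$ of $e_\mu$, as we may, both $u_\mu$ and $v_{\mu'}$ lie in the range of $\Pi_e$. Since $Au_\mu=A\chi_\mu''u_\mu$, Lemma \ref{lem:mart} applies.
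\end{proof}

Put $\Theta_T=\lambda^{\alpha-1/2}T^{-1/2}$. Since $T\le\tau$, we have $\Theta_T\ge\lambda^{\alpha-3/4}$.

\begin{lemma}\label{lem:comm}
Assume $(P_T)$, and let $g$ be as in Proposition \ref{prop:wave}. Then
\[
\|h^{-1}V_{\rm f}\|_T+\|\cB(V_{\rm f},g)\|_T+\|\cB(V_{\rm m},g)\|_T\prec\Theta_T .
\]
\end{lemma}

\begin{proof}
\emph{The finest scales.} Let $\ell=h^{4/5}$ and $A=\ell^{-\alpha}B_1V_{\rm f}B_2$, where $B_1,B_2\in\{I,\Op(g)\}$. Truncate the kernels of $B_1$ and $B_2\chi''_\mu$ as in (C1). Then $A_k$ is linear in the restriction of $V_{\rm f}$ to $\{(k-1)\ell\le t\le(k+2)\ell\}$. The field $V_{\rm f}$ is centred, has range of dependence at most $\ell$, and is independent of $W_{\rm s}$ and $g$. So Definition \ref{def:cent} holds, with $\cF_k$ generated by $q_0,\dots,q_{J_1}$ and $V_{\rm f}|_{\{t\le(k-2)\ell\}}$. Lemma \ref{lem:dec} bounds the first two terms by
\[
h^{-1}\ell^{\alpha+1/2}T^{-1/2}=h^{2\eta}T^{-1/2}\lesssim\Theta_T .
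\]

\emph{The intermediate scales.} These are not independent of $W_{\rm s}$. We prove the following statement by induction on $m\geq0$. If $J\le i\le J_1$, if $g$ depends only on $q_0,\dots,q_i$, and if $g,\partial_\xi g\in\Sigma(\ell_i)$, then
\begin{equation}\label{eq:ind}
\sum_{i<j\le J_1}\|\cB(V_j,g)\|_T\prec\Theta_T+\lambda^{m/4}h^{-1}.
\end{equation}
For $m=0$ this follows from (C2). A fixed large $m$ gives the lemma.

Assume \eqref{eq:ind} for $m$. The sum has $O(\log(1/h))$ terms, so we may treat them one at a time. Let $\ell=\ell_j$. By (C2), $\cB(V_j,g)=\Op(b)+O(h)$, where $b\in\ell^{\alpha-1}\Sigma(\ell)$ and $b(x,\xi)$ is linear in the derivatives of $V_j$ at $x$. If $\ell\ge T$, then $\|\Op(b)\|\lesssim\ell^{\alpha-1}\le\Theta_T$, and we are done. Otherwise we shift $b$ along free rays. Put
\[
b^+(x,\xi)=b(x+10\ell\xi,\xi),\qquad g_1(x,\xi)=\int_0^{10\ell}b(x+s\xi,\xi)\,ds\in\ell^\alpha\Sigma(\ell).
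\]
Then $\xi\cdot\partial_xg_1=b^+-b$. By \eqref{eq:comm}, with $H_{\rm s}$ in place of $H$,
\begin{multline}\label{eq:five}
\Op(b)=\Op(b^+)-\tfrac\ri h[H_{\rm s},\Op(g_1)]-\tfrac{\ri h}2\Op(\Delta_xg_1)\\
+\cB\Big(W_0+\sum_{j'\le j}V_{j'},\,g_1\Big)+\sum_{j<j'\le J_1}\cB(V_{j'},g_1).
\end{multline}
We estimate the five terms on the right in the norm $\|\cdot\|_T$.

For the first, let $e\cdot e_\mu\ge2^{-1/2}$. On $\supp\chi_\mu''$ we have $0.6\le\xi\cdot e\le1.1$. For $x$ in the $k$-th slab, $b^+\chi_\mu''$ is therefore linear in the restriction of $V_j$ to $\{(k+5)\ell<t<(k+13)\ell\}$. Let $\cF_k$ be generated by all $q_{j'}$ with $j'\ne j$, together with $q_j|_{\{t\le(k+2)\ell\}}$. Then $g$ is $\cF_k$-measurable, while the above restriction of $V_j$ is centred and independent of $\cF_k$. Thus $\ell^{1-\alpha}\Op(b^+)\chi''_\mu$ is $(e,\ell)$-centred after truncation of its kernel. Lemma \ref{lem:dec} gives
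\[
\|\Op(b^+)\|_T\prec\ell^{\alpha-1/2}T^{-1/2}\le\Theta_T .
\]

By the definition of $\|\cdot\|_T$, the second term is at most $2T^{-1}\|\Op(g_1)\|\lesssim\ell^\alpha/T\le\Theta_T$. The third is $O(h\ell^{\alpha-2}\tau^{-2})=O(h^{2\eta}/\lambda)=O(\lambda)$. By (C2), the fourth is $O(\ell^{2\alpha-1}/\tau)=O(\lambda^{2\alpha-3/2})$. These two are also $O(\Theta_T)$.

For the fifth, note that $g_1$ depends only on $q_0,\dots,q_j$. Since $\ell^\alpha/\tau\le\lambda^{1/4}$, we have $g_1,\partial_\xi g_1\in\lambda^{1/4}\Sigma(\ell_j)$. The induction hypothesis therefore bounds this term by $\lambda^{1/4}(\Theta_T+\lambda^{m/4}h^{-1})$. This proves \eqref{eq:ind} for $m+1$.
\end{proof}

\begin{lemma}\label{lem:P}
Property $(P_T)$ holds for all $T\in[h,\tau]$.
\end{lemma}

\begin{proof}
Let $\chi,\psi$ have disjoint supports. Choose cutoffs $\psi'=1$ near $\supp\psi$ and $\psi''=1$ near $\supp\psi'$, with $\supp\psi''$ disjoint from $\supp\chi$. Let $u=R_{T'}\chi f$ with $\|f\|=1$. Pairing the equation for $u$ with $\psi^2u$ and taking imaginary parts, we get
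\begin{equation}\label{eq:pos}
\|\psi u\|^2\le T'|\langle Au,u\rangle|,\qquad A=\cB\big(W_{\rm s},\ \psi^2-\psi(\infty)^2\big).
\end{equation}
By (C2) and (C3), $\|A\|\lesssim h^{-1/5}$ and $A=\psi'A\psi'+O(h^\infty)$.

If $T'\le h^{1/4}$, this gives $\|\psi R_{T'}\chi\|^2\lesssim h^{1/20}\|\psi'R_{T'}\chi\|^2+O(h^\infty)$. Iterating with nested cutoffs proves $(P_{T'})$.

Now assume $(P_T)$, and let $T\le T'\le\min\{\tau,\lambda^{-1/4}T\}$. We have $u=R_Tf_1$, where
\[
f_1=(T/T')\chi f+\ri(T/T'-1)u .
\]
Put $\tilde u=R_T\psi''f_1$. Then $\|\tilde u\|_T\le\|\psi''u\|$, and $\psi'(u-\tilde u)$ is negligible by $(P_T)$. So we may replace $u$ by $\tilde u$ on the right of \eqref{eq:pos}, with a negligible error. By (C2) and Lemma \ref{lem:comm},
\[
T'\|A\|_T\prec T'(\lambda^{\alpha-1}+\Theta_T)\lesssim\lambda^{1/4}.
\]
Hence a bound $\|\psi''R_{T'}\chi\|\prec h^s$ implies $\|\psi R_{T'}\chi\|\prec\lambda^{1/8}h^s$. Iteration proves $(P_{T'})$. Since $\lambda\le h^\eta$, a bounded number of such steps leads from $h^{1/4}$ to $\tau$.
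\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wave}]
It remains to pass from $H_{\rm s}$ to $H=H_{\rm s}-V_{\rm f}$. Let $k_1$ be the largest integer with $2^{-k_1}\tau\ge h$. Let $P_0$, $P_k$ ($1\le k\le k_1$) and $P_\infty$ be the spectral projections of $\tau|H_{\rm s}|/h$ for $[0,2]$, $(2^k,2^{k+1}]$ and $(2^{k_1+1},\infty)$, respectively.

Let $A$ be either $h^{-1}V_{\rm f}$ or $\cB(V_{\rm m}+V_{\rm f},g)$. Then $\|A\|\lesssim h^{-2/5}$. Fix a small $\sigma>0$, and put $\rho=h^{-\sigma}\lambda^{\alpha-3/4}$. We apply Lemmas \ref{lem:comm} and \ref{lem:P} with $T=2^{-\max\{k,l\}}\tau$. Outside an event of probability $O(h^N)$, they give
\[
\|P_kAP_l\|\lesssim\rho\,2^{(k+l)/2},\qquad 0\le k,l\le k_1 .
\]

Let $\cN(u)=1$ and $Z=\sum_{k\le k_1}2^{k/2}\|P_ku\|$. We have $\|P_\infty u\|\le\|H_{\rm s}u\|\lesssim h^{3/5}$. For $1\le k\le k_1$,
\[
2^k\|P_ku\|\le\tau h^{-1}\|P_k(Hu+V_{\rm f}u)\|\lesssim1+\rho\,2^{k/2}Z .
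\]
Hence $Z\lesssim1+k_1\rho Z$. As $k_1\rho\to0$, it follows that $Z\lesssim1$. Therefore $|\langle Au,u\rangle|\lesssim\rho Z^2+h^{1/5}\lesssim\rho$.
\end{proof}

\section{Proof of the Commutator Estimate}\label{sec:proof}

We now prove Theorem \ref{thm:key}, using the reductions of \S\ref{sec:red}. Fix $h<\eps^{1/2}$ with $1/h\in\mathbb N$, and choose $J$ as in \S\ref{sec:waves}. On $E_0\cap\dots\cap E_J$, let $g$ be the symbol of Proposition \ref{prop:corr}. Off this event put $g=0$. Then $g_0-g$ satisfies the hypotheses of Proposition \ref{prop:wave}.

Suppose that all the $E_j$ hold. Let $r$ be the difference of the two sides of \eqref{eq:sub}. Let $\chi$ be a cutoff supported in $\{\frac34\le|\xi|\le\frac32\}$ and equal to $1$ where $||\xi|-1|\le\frac1{50}$. Then $0\le r\chi\in\tau^{-1}\Sigma(\lambda)$. After rescaling, the sharp G\aa rding inequality gives
\[
\Re\langle\Op(r\chi)u,u\rangle\ge-Ch\lambda^{-3}\|u\|^2 .
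\]
By \eqref{eq:near1}, the proof of \eqref{eq:ell} applies to this $\chi$. Hence $\|\Op(r)(1-\chi)u\|\lesssim\tau^{-1}h^\alpha\cN(u)$. Moreover, \eqref{eq:comm} and (C2) show that
\[
\Op\big(Xg-\nabla V_{\rm c}\cdot\partial_\xi g_0\big)=\tfrac\ri h[H,\Op(g)]-\cB(V-V_{\rm c},g)-\cB(V_{\rm c},g_0)+O(h\lambda^{-3}).
\]
Together these give
\begin{multline*}
\Re\langle\cB(V,g_0)u,u\rangle\le\Re\big\langle\tfrac\ri h[H,\Op(g)]u,u\big\rangle\\
+\Re\langle\cB(V_{\rm m}+V_{\rm f},g_0-g)u,u\rangle+C(\delta+\lambda^{1/4})\cN(u)^2 .
\end{multline*}
The first term on the right is at most $2\|\Op(g)\|\cN(u)^2\lesssim\delta\cN(u)^2$. By Proposition \ref{prop:wave}, the second is at most $\delta\cN(u)^2$ outside an event of probability $O(h^N)$.

We sum these probabilities over the integers $1/h>\eps^{-1/2}$, and use Lemma \ref{lem:prob}. This gives $\Re\langle\cB(V,g_0)u,u\rangle\le C\delta\cN(u)^2$ for all $h$ and $u$, outside an event of probability $O(\eps^N)$ for every $N$. The same holds for $-g_0$. Since $C$ does not depend on $\delta$, Theorem \ref{thm:key} follows. \qed

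\section{Sharpness of the Exponent}\label{sec:sharp}

To prove Theorem \ref{thm:sharp}, we place random signs in thin rings and show that each sufficiently thin ring carries a periodic ray.

Choose coordinates with $0\in\Omega$. Let $(r,\vartheta)$ be polar coordinates in the $(x_1,x_2)$-plane, and let $x''$ denote the remaining variables, if any. Let $r_j=r_0(1+1/j)$ with $r_0$ small. Take $\varphi\in C_c^\infty(0,1)$, not identically zero, and $\phi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Both take values in $[0,1]$. For $j\ge j_0$, with $\ell=\ell_j$ and $y=\log(r/r_j)$, put
\[
q_j=\ell^\alpha\,\phi(y/\ell)\,\phi(|x''|/\ell)\sum_{k=0}^{2^j-1}Y_{j,k}\,\varphi\Big(\frac{\vartheta}{2\pi\ell}-k\Big),
\]
where the $Y_{j,k}$ are independent uniform signs. For $j<j_0$ put $q_j=0$. If $j_0$ is large, the rings $\{|y|\le4\ell_j\}$ are disjoint. Hence $|q|\le1$, and Assumption \ref{ass:q} holds.

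\begin{lemma}\label{lem:closed}
Let $\alpha<3/4$. Almost surely, for every $\eps\in(0,1)$ and all large $j$, the metric $(1+\eps q)|dx|^2$ has a closed geodesic in the $j$-th ring.
\end{lemma}

\begin{proof}
In the $j$-th ring, $q$ does not depend on $x''$ near $x''=0$. So we may work in this plane. There the length element, divided by $r_j$, is
\[
e^y(1+\eps q_j)^{1/2}(d\vartheta^2+dy^2)^{1/2}.
\]

\emph{Step 1: shortcuts.} Group the angular cells into blocks of $m=\lfloor\ell^{-1/2}j^{-2}\rfloor$ consecutive cells, ignoring any left over. Each block has angular length $L=2\pi\ell m$. Over a block starting at $\vartheta_0$, consider the detour
\[
y=-\ell+\ell\sin\big(\pi(\vartheta-\vartheta_0)/L\big).
\]
Since $y\le0$ and $(1+v)^{1/2}\le1+v/2$, its length is at most
\[
L+C\ell^2/L+\eps\ell^\alpha\sum_kw_kY_{j,k}.
\]
The sum is over the cells of the block. The weights satisfy $0\le w_k\lesssim\ell$, and a fixed proportion of them are at least $c\ell$. Call the block \emph{good} if the sum is at most $-c'\ell\sqrt m$. By the Paley--Zygmund inequality and symmetry, for small $c'$ each block is good with probability at least $c'$. Different blocks are independent.

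Since $\alpha<3/4$, for large $j$ the detour over a good block has length at most
\[
L+Cj^2\ell^{3/2}-c\,\eps j^{-1}\ell^{\alpha+3/4}\le L-10\ell^{3/2}.
\]
Every angular interval of length $\ell^{1/2}$ contains at least $cj^2$ blocks. The probability that some such interval contains no good block is $O(\ell^{-1}e^{-cj^2})$. By the Borel--Cantelli lemma, almost surely this happens for only finitely many $j$.

For all large $j$, therefore, an arc of the circle $\{y=-\ell\}$ with angle $\Delta\ge\ell^{1/2}$ can be replaced by a homotopic curve in $\{|y|\le\ell\}$ of length at most
\begin{equation}\label{eq:short}
\Delta-10\ell^{3/2}\lfloor\Delta\ell^{-1/2}\rfloor\le(1-5\ell)\Delta<e^{-3\ell}\Delta .
\end{equation}

\emph{Step 2: minimization.} Let $\gamma$ be a shortest closed curve of winding number one in the compact annulus $\{|y|\le3\ell\}$. It does not enter $\{y>\ell\}$, since replacing $y$ by $\min\{y,\ell\}$ would shorten it. By \eqref{eq:short} with $\Delta=2\pi$, it does not lie entirely in $\{y\le-\ell\}$, where $q=0$.

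Suppose that $\gamma$ touches $\{y=-3\ell\}$. Then it has a subarc in $\{y\le-\ell\}$ which touches this circle and has both endpoints on $\{y=-\ell\}$. Let $\Delta\geq0$ be the modulus of the change of angle along this subarc. The subarc has length at least $e^{-3\ell}(\Delta^2+16\ell^2)^{1/2}$. By minimality its length is at most $e^{-\ell}\Delta$, which forces $\Delta\ge\ell^{1/2}$. Now \eqref{eq:short} contradicts minimality. So $\gamma$ lies in the open annulus, and is a geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The coefficient $n$ is smooth in a neighbourhood $U\subset\Omega$ of the closed geodesic. For each $T>0$, the Gaussian beam construction \cite{Ra} gives smooth functions $w_k(t,x)$, compactly supported in $U$ for each $t$, such that
\[
\|w_k\|\to0,\qquad\|n^{1/2}\partial_tw_k\|\to1,\qquad\|(n\partial_t^2-\Delta)w_k\|\to0
\]
uniformly for $0\le t\le T$.

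Suppose that $\Cstab(\omega)\le C$ for all $\omega\ge\omega_0$. Let $v_k=\varphi(t/T)w_k$. Its Fourier transform in $t$ has compact support in $U$, so \eqref{eq:stab} applies to it for $|\omega|\ge\omega_0$. By Plancherel's theorem, in the norm of $L^2(\R\times U)$,
\[
\|\partial_tv_k\|\le C\|(n\partial_t^2-\Delta)v_k\|+\omega_0\|v_k\| .
\]
Letting $k\to\infty$ gives $T^{1/2}\le C'T^{-1/2}$, with $C'$ independent of $T$. This is false for large $T$.
\end{proof}

\section{Appendix}

The following lemma is a form of the classical adiabatic invariance of the action.

\begin{lemma}\label{lem:adiab}
Let $K(t)$ be self-adjoint operators on a Hilbert space, with $\frac14\le K\le2$, $\|\dot K\|\lesssim h^{-1/5}$ and $\|\ddot K\|\lesssim h^{-1}$. Let $h$ be small, and let $h^2\ddot u+Ku=0$. Then $|u|+|h\dot u|$ changes by at most a constant factor on any fixed bounded interval.
\end{lemma}

\begin{proof}
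Let $\Lambda=K^{1/2}$ and $y_\pm=K^{1/4}u\mp\ri hK^{-1/4}\dot u$. Let $Q_{\rm s}$ and $Q_{\rm a}$ be the self-adjoint and skew-adjoint parts of $Q=(\frac{d}{dt}K^{1/4})K^{-1/4}$. Differentiation gives
\[
\dot y_\pm=\big(\pm\tfrac\ri h\Lambda+Q_{\rm a}\big)y_\pm+Q_{\rm s}y_\mp,\qquad\frac d{dt}\big(|y_+|^2+|y_-|^2\big)=4\Re\langle Q_{\rm s}y_+,y_-\rangle .
\]
The operator $Z=\int_0^\infty e^{-s\Lambda}Q_{\rm s}e^{-s\Lambda}\,ds$ solves $\Lambda Z+Z\Lambda=Q_{\rm s}$. By the holomorphic functional calculus, $\|Q\|+\|Z\|\lesssim\|\dot K\|$ and $\|\dot Z\|\lesssim\|\ddot K\|+\|\dot K\|^2$. Hence
\[
\mathcal E=|y_+|^2+|y_-|^2-4h\Im\langle Zy_+,y_-\rangle
\]
is comparable to $|u|^2+|h\dot u|^2$. In its derivative the terms containing $\langle Q_{\rm s}y_+,y_-\rangle$ cancel. This leaves $|\dot{\mathcal E}|\lesssim h(\|\ddot K\|+\|\dot K\|^2)\mathcal E\lesssim\mathcal E$, and Gronwall's lemma applies.
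\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mat}]
We use the finite-range decomposition of \cite{Ba}. Let $\Phi\ge0$ be an even, non-zero Schwartz function whose Fourier transform is supported in $[-1,1]$. With $\langle k\rangle=(1+|k|^2)^{1/2}$ and a suitable normalization of $\Phi$,
\[
\langle k\rangle^{-2s-d}=\int_0^\infty t^{2s+d}\,\Phi(t\langle k\rangle)\,\frac{dt}t .
\]
By finite propagation speed for the Klein--Gordon equation, $\Phi(t\langle k\rangle)$ is the Fourier transform of a function supported in $\{|x|\le t\}$. Split the integral into the ranges $t\ge1$ and $\ell_j\le t<2\ell_j$, $j\ge1$. This represents $Z$ as a sum of independent stationary Gaussian fields $Z_j$, $j\geq0$, with $\E|\nabla^mZ_j|^2\le C_m\ell_j^{2(s-m)}$. For $j\ge1$, $Z_j$ has range of dependence $2\ell_j$. No condition on the range is needed for $j=0$ if $\varrho>\operatorname{diam}\Omega$.

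Fix $\frac34<\alpha<s$. Let $(\zeta_{j,z})_z$ be a smooth partition of unity at scale $\ell_j$. Let $G_{j,z}$ be the event that
\[
|\nabla^mZ_j|\le C_m''\eps^{-1/2}\ell_j^{\alpha-m}\quad\text{on }\supp\zeta_{j,z},\quad\text{for all }m\geq0 .
\]
By Sobolev embedding and Gaussian concentration, the $C_m''$ can be chosen so that $G_{j,z}$ fails with probability $O(\exp(-\eps^{-1}\ell_j^{2(\alpha-s)}))$.

The fields $q_j=\eps^{1/2}\phi\sum_z\mathbf 1_{G_{j,z}}\zeta_{j,z}Z_j$ are odd functions of $Z_j$, hence centred. They satisfy Assumption \ref{ass:q} with constants independent of $\eps$. Outside an event of probability $O(e^{-c/\eps})$ we have $\eps\phi Z=\eps^{1/2}\sum_jq_j$. Now apply Theorem \ref{thm:main} with amplitude $\eps^{1/2}$.
\end{proof}

\end{document}
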